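\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sp}{\mathrm{Sp}}
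\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Catd}{\mathrm{Cat}^{\mathrm{dual}}}
\newcommand{\CycSp}{\mathrm{CycSp}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\bu}{\mathrm{bu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Unitary rotation invariance of algebraic $K$-theory}
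\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complex $J$-homomorphism becomes null, as a map of spectra, in the units of the algebraic $K$-theory of the sphere. This extends Lurie's rotation invariance theorem from the circle to the infinite unitary group, and from $\EE_2$ to $\EE_\infty$. We then construct a map of commutative ring spectra $\bS[\SU]\to K(\MU)$ which lifts the exterior generators of $\THH(\MU)$, and a similar map for every commutative complex Thom spectrum. It follows that $\SU$ acts on the noncommutative motive of every $\MU$-linear stable $\infty$-category. We show that topological Hochschild homology relative to $\MU$ is the homotopy orbit spectrum of this action.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An invertible spectrum has a class in the algebraic $K$-theory of the sphere, and a complex vector space $V$ determines an invertible spectrum $\bS^V$. These assignments define maps of connective spectra
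\[
\ku\xrightarrow{\ J\ }\pic(\bS)\xrightarrow{\ \kappa\ }\gl K(\bS).
\]
The composite vanishes on $\pi_0$, because an even sphere has Euler characteristic one. Lurie's rotation invariance theorem \cite{Lurie} is a coherent form of this observation. Looping $\CP^\infty\to\BU$ twice gives an $\EE_2$-map
\[
\ZZ\to\ZZ\times\BU\to\Pic(\bS),
\]
and hence an action of the circle on the $\infty$-category $\Catp$ of small idempotent-complete stable $\infty$-categories. The monodromy of this action is the double suspension. Lurie proves that $K$-theory is invariant under it.

The same $\EE_2$-geometry lies behind the theorem of Annala and Pstr\k{a}gowski that the cellular Tate filtration, which is built from the spheres $\bS^{q\CC}$, is lax $\EE_2$-monoidal \cite{AP}. Their proof starts from a construction in \cite{Lurie}, and they show that for this filtration $\EE_2$ cannot be improved to $\EE_3$. Our first result is that $K$-theory has no such limitation, once the spheres are indexed by all complex vector spaces.

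\begin{theorem}[\ref{thm:rotation}, \ref{cor:invariance}]\label{thm:A}
The map of spectra $\kappa\circ J\colon\ku\to\gl K(\bS)$ is null. Consequently, the universal localizing invariant $\Catp\to\Mot$ is invariant under the action of the infinite unitary group $\UU=\Omega^\infty\Sigma\ku$ on $\Catp$.
\end{theorem}

Restricting to $\UU(1)\subset\UU$ gives Lurie's theorem, which our proof does not use. The analogue for real vector spaces is false; see Remark \ref{rem:real}.

In virtual dimension zero, the statement is close to results from manifold topology. Waldhausen showed that $\mathrm{BO}\to\Omega^\infty K(\bS)$ factors through $\Omega^\infty\bS$ \cite{Waldhausen}. B\"okstedt and Waldhausen related the factorization to multiplication by $\eta$ \cite{BW}, and Rognes proved that it can be made one of infinite loop spaces \cite{Rognes}. The restriction of Theorem \ref{thm:A} to $\bu=\tau_{\geq2}\ku$ should follow from these results, and we claim only a new proof of that case. They do not cover Lurie's circle, which comes from $\pi_0\ku$.

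Our main application concerns the $K$-theory of complex bordism. There is a well-known equivalence $\THH(\MU)\simeq\MU\otimes\bS[\SU]$, and there are similar ones for other Thom spectra \cite{BCS,Blumberg}. We show that the second factor comes from $K$-theory.

\begin{theorem}[\ref{con:lambda}, \ref{thm:splitting}]\label{thm:B}
Let $x\to\ku$ be a map of connective spectra, let $M$ be its Thom spectrum, and let $G=\Omega^\infty\Sigma x$. There is a map of commutative ring spectra
\[
\lambda\colon\bS[G]\longrightarrow K(M)
\]
whose composite with the trace induces an equivalence $M\otimes\bS[G]\simeq\THH(M)$. In particular, there are such maps $\bS[\SU]\to K(\MU)$ and $\bS[\UU]\to K(\MUP)$.
\end{theorem}

Thus $M\otimes K(M)\to\THH(M)$ has a section as a map of commutative $M$-algebras. Moreover, $G$ acts on the noncommutative motive of any $M$-linear stable $\infty$-category $\cC$, and so on $K(\cC)$, on the cyclotomic spectrum $\THH(\cC)$, and on $\TC(\cC)$. The orbits of this action are the relative theories.

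\begin{theorem}[\ref{thm:orbits}, \ref{cor:tc}]\label{thm:C}
Let $(M,G)$ be $(\MU,\SU)$ or $(\MUP,\UU)$.
\begin{enumerate}
\item For $M$-linear $\cC$ there is a natural equivalence of spectra with circle action
\[
\THH(\cC/M)\simeq\THH(\cC)_{hG}.
\]
Hence $\THH(\cC/M)$ is a cyclotomic spectrum, and is the realization of a noncommutative motive over the sphere.
\item For a connective associative $\MU$-algebra $R$, this cyclotomic structure satisfies
\[
\TC(R/\MU)^\wedge_p\simeq\big(\TC(R)_{h\SU}\big)^\wedge_p .
\]
The spectrum $K(R/\MU):=K(R)_{h\SU}$ has a trace map to $\TC(R/\MU)$, and this map satisfies the $p$-adic Dundas--Goodwillie--McCarthy theorem.
\end{enumerate}
\end{theorem}

The existence of some Frobenius on $\THH(-/\MU)$ is not new. Carmeli and Luecke prove that $\MU$ is a cyclotomic base, a result which they attribute to unpublished work of Devalapurkar, Hahn, Raksit and Yuan \cite{CL}. Blumberg, Mandell and Yuan construct precyclotomic structures on equivariant forms of $\MU$ and $\MUP$ \cite{BMY}. To our knowledge, the map $\lambda$, the action on motives and the description by orbits have not appeared before. They show that descent along $\THH(R)\to\THH(R/\MU)$, a basic tool for computing motivic filtrations \cite{HRW}, already takes place in $K$-theory; see Remark \ref{rem:descent}.

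\subsection{Sketch of the argument}

Let $V$ be a normed complex vector space with open unit ball $A$. By Efimov's theorem \cite{Efimov}, the category of sheaves on $A$ has an invertible motive, and extension by zero $j_!\colon\Shv(A)\to\Shv(V)$ is an equivalence on motives. We construct a path of functors from $j_!$ to $j_!\otimes\bS^{-V}$. Cancelling $j_!$ then gives a path from $1$ to $[\bS^{-V}]$ in $K(\bS)$.

The functors send $F$ to the sheaf whose stalk at $y\in V$ is the compactly supported cohomology of $F$ on a convex set. At first this set is the point $y$. It grows to a closed ball, and we rotate the centre of that ball from $y$ to $-y$. We then intersect with an open ball around $y$ and let the open ball shrink. What is left in the limit is the stalk $F_y$ tensored with the compactly supported cohomology of an open ball.

For the maximum norm, a ball in a direct sum is a product of balls. The path is therefore multiplicative in $V$ on the nose, which accounts for all the $\EE_\infty$-coherences. The only real work is to show that the path induces a map of motives, which we do in Proposition \ref{prop:continuous}.

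The passage between closed balls and shifted open balls is familiar from the sheaf quantization of the geodesic flow by Guillermou, Kashiwara and Schapira \cite{GKS}. The idea of computing Euler characteristics in $K$-theory from local data goes back to the index theorem of Dwyer, Weiss and Williams \cite{DWW} and to Beilinson \cite{Beilinson}.

\subsection{Conventions}

Commutative means $\EE_\infty$, and $K$ is nonconnective $K$-theory. We write $\bS[G]=\Sigma^\infty_+G$. The spectra $\gl R$ and $\pic(R)$ are connective. Cyclotomic spectra are those of \cite{NS}, and $\TC=\map_{\CycSp}(\bS,-)$. An $M$-linear category is a $\Perf(M)$-module in $\Catp$. For such a category we put $\THH(\cC/M)=\THH(\cC)\otimes_{\THH(M)}M$, where $M$ has the trivial circle action. Spaces on which we consider sheaves are locally compact, second countable, Hausdorff and of finite dimension.

\section{Preliminaries}

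\subsection{Motives of categories of sheaves}

\begin{recollection}[Motives]\label{rec:motives}
Let $h\colon\Catp\to\Mot$ be the universal localizing invariant which preserves filtered colimits. The target is stable and presentably symmetric monoidal with compact unit $\one$, and $h$ is symmetric monoidal. There is an equivalence of lax symmetric monoidal functors $K\simeq\map(\one,h(-))$ \cite{BGT13,BGT14}.

We write $h(R)=h(\Perf(R))$. For commutative $R$, the map $\kappa\colon\pic(R)\to\gl K(R)$ is obtained by applying $h$ to the functors $\Perf(\bS)\to\Perf(R)$ which select invertible modules.

Topological Hochschild homology factors through a symmetric monoidal, colimit-preserving functor $\Mot\to\CycSp$. On maps out of the unit, this functor induces the cyclotomic trace \cite{BGT13,BGT14,NS}.
\end{recollection}

\begin{recollection}[Dualizable categories]
A colimit-preserving functor of presentable stable $\infty$-categories is \emph{strongly continuous} if its right adjoint also preserves colimits. Dualizable categories and strongly continuous functors form a symmetric monoidal subcategory $\Catd\subset\mathrm{Pr}^L_{\mathrm{st}}$. Efimov shows that $h$ extends uniquely along $\mathrm{Ind}\colon\Catp\to\Catd$ to a localizing invariant \cite{Efimov}. The extension is again symmetric monoidal \cite{EfimovRigid,KNP}, and we also denote it by $h$.
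\end{recollection}

\begin{recollection}[Sheaves]\label{rec:sheaves}
Let $\Corr$ be the $(2,1)$-category of spaces and correspondences, symmetric monoidal under the product. Sheaves of spectra define a symmetric monoidal functor $\Shv\colon\Corr\to\mathrm{Pr}^L_{\mathrm{st}}$ which takes $X\xleftarrow{f}Z\xrightarrow{g}Y$ to $g_!f^*$ \cite{Volpe,Scholze}. Each $\Shv(X)$ is dualizable, and we write $h(X)=h(\Shv(X))$.

Efimov proves that $h(X)\simeq\Gamma_c(X;\one)$ \cite{Efimov}. We only use the special case $h([0,\infty))\simeq0$. Together with monoidality and the fibre sequences $h(X\setminus Z)\to h(X)\to h(Z)$ for closed $Z\subset X$, it implies:
\begin{enumerate}
\item $h(Y\times[0,\infty))\simeq0$ for every $Y$;
\item pullback $\one\to h(B)$ is an equivalence if $B$ is a nonempty compact convex set, since $B$ is homeomorphic to a cube;
\item $h(\RR^n)\simeq\Sigma^{-n}\one$.
\end{enumerate}
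\end{recollection}

\subsection{Criteria for strong continuity}

\begin{definition}
A map $q\colon Z\to Y$ is a \emph{submersion with boundary} if every point of $Z$ has an open neighbourhood which is homeomorphic over $Y$ to an open subset of $H\times Y$, where $H$ is a Euclidean space or a closed half-space.
\end{definition}

\begin{lemma}\label{lem:criteria}
The following functors are strongly continuous:
\begin{enumerate}
\item $f^*$ for $f$ proper, and $j_!$ for $j$ an open embedding;
\item $q_!$ for $q$ a submersion with boundary;
\item the fibre of a natural transformation between strongly continuous functors;
\item a colimit-preserving functor $T$ with values in $\Shv(Y)$, if $Y$ is a finite union of closed subsets $Y_i$ and each composite of $T$ with restriction to $Y_i$ is strongly continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the right adjoints are $f_*=f_!$ and $j^*$.

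For (2), we can check that $q^!$ preserves colimits after restricting to an open cover of $Z$. So we may assume that $Z=H\times Y$, in which case $q_!=\Gamma_c(H;-)\otimes\id$. The right adjoint of $\Gamma_c(H;-)$ sends a spectrum to a shift of the corresponding constant sheaf on the interior of $H$, extended by zero. It therefore preserves colimits.

In (3), the right adjoint is the cofibre of a transformation between the right adjoints.

For (4), let $i_S$ be the inclusion of $\bigcap_{i\in S}Y_i$, for $S$ a nonempty set of indices. By (1), each $i_S^*T$ is strongly continuous. The identity of $\Shv(Y)$ is a finite limit of the functors $i_{S*}i_S^*$. Hence the right adjoint $T^R$ is a finite limit of the colimit-preserving functors $T^Ri_{S*}i_S^*\simeq(i_S^*T)^Ri_S^*$.
\end{proof}

\section{A deformation of the diagonal}

In this section we construct the path of functors described in the introduction, in families, and show that it is strongly continuous.

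\begin{notation}\label{not:bundle}
Let $B$ be a nonempty compact convex subset of a Euclidean space. Let $E\to B$ be a complex vector bundle of finite rank with a continuous fibrewise norm $|\cdot|$, which need not be hermitian. We write $j\colon A\hookrightarrow E$ for the bundle of open unit balls. The bundle $E$ is trivial, and radial rescaling shows that its bundles of open balls, closed balls and spheres are trivial as well.
\end{notation}

\begin{construction}\label{con:kernel}
Let $I=[0,3]$. Define continuous functions $\rho,r\colon I\to\RR$ and $c\colon I\to\CC$ as follows:
\[
\begin{array}{c|ccc}
 & \rho & c & r\\ \hline
0\leq t\leq1 & 4t & 1 & 7\\
1\leq t\leq2 & 4 & e^{\pi i(t-1)} & 7\\
2\leq t\leq3 & 4 & -1 & 7(3-t)
\end{array}
\]
For $(v,y,t)\in(E\times_BE)\times I$, put $z=y+r(t)v$. Let
\[
X=X(E)=\big\{(v,y,t)\ :\ |v|<1,\quad|z|<1,\quad|z-c(t)y|\leq\rho(t)\big\}.
\]
This is a locally closed subset. It defines a correspondence
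\[
A\xleftarrow{\ z\ }X\xrightarrow{\ (y,t)\ }E\times I,
\]
and we write $T\colon\Shv(A)\to\Shv(E\times I)$ for the associated functor.
\end{construction}

\begin{lemma}\label{lem:ends}
The restrictions of $X$ to $t=0$ and to $t=3$ are the correspondences
\[
A\xleftarrow{\ \id\ }A\xrightarrow{\ j\ }E
\qquad\text{and}\qquad
A\xleftarrow{\ \mathrm{pr}_1\ }A\times_BA\xrightarrow{\ j\circ\mathrm{pr}_1\ }E .
\]
\end{lemma}

\begin{proof}
At $t=0$, the last inequality says that $z=y$, so that $v=0$. At $t=3$, we have $z=y$ by definition. The first two inequalities then say that $(y,v)\in A\times_BA$, and they imply the third.
\end{proof}

\begin{proposition}\label{prop:continuous}
The functor $T$ is strongly continuous.
\end{proposition}

\begin{proof}
We cover $E\times I$ by the closed subsets
\begin{align*}
Y_1&=\{t\leq2\},\\
Y_2&=\{t\geq2,\text{ and }r\leq1\text{ or }|y|\leq2\},\\
Y_3&=\{t\geq2,\ r\geq1,\ |y|\geq2\}.
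\end{align*}
By base change, the composite $T_k$ of $T$ with restriction to $Y_k$ is given by the part $X_k$ of $X$ lying over $Y_k$. By Lemma \ref{lem:criteria}(4), it suffices to treat each $T_k$.

\emph{The functor $T_1$.} Here $r=7$. If $|z|<1$ and $|z-cy|\leq\rho$, then $|y|<5$ and so $|z-y|<6$. The condition $|v|<1$ is therefore automatic, and
\[
X_1\cong\{(z,y,t)\in A\times_BY_1\ :\ |z-cy|\leq\rho\}.
\]
Let $q\colon D\to Y_1$ be the bundle of closed unit balls, and define $\mu\colon D\to E$ by $\mu(w,y,t)=cy+\rho w$. The map $\mu$ is proper because $|c|=1$. The induced map $\pi\colon\mu^{-1}(A)\to X_1$ is proper, and its fibres are points or closed balls. By proper base change, $\id\to\pi_*\pi^*=\pi_!\pi^*$ is an equivalence. Hence $T_1\simeq q_!\mu^*j_!$, which is strongly continuous by Lemma \ref{lem:criteria}(1) and (2).

\emph{The functor $T_2$.} Here $c=-1$ and $\rho=4$. The conditions $|v|<1$ and $|z|<1$ imply $|y|\leq2$ on $Y_2$, so that $|z+y|\leq4$ is automatic. Let $q\colon D\to Y_2$ and $q'\colon\partial D\to Y_2$ be the bundles of closed unit balls and of unit spheres. Let $\mu$ and $\mu'$ be the proper maps from these to $E$ given by $(v,y,t)\mapsto y+rv$. Then $X_2=\mu^{-1}(A)\setminus\partial D$, so
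\[
T_2\simeq\mathrm{fib}\big(q_!\mu^*j_!\to q'_!\mu'^*j_!\big).
\]
This is strongly continuous by Lemma \ref{lem:criteria}(1)--(3).

\emph{The functor $T_3$.} Since $r\geq1$, we can again use $z$ as a coordinate in place of $v$. Define functions on $A\times_BY_3$ by
\[
g_1=|z+y|-4,\qquad g_2=\max\big(g_1,\ r-|z-y|\big),
\]
and put $Z_k=\{g_k\leq0\}$. Then $Z_2\subset Z_1$ is closed and $X_3=Z_1\setminus Z_2$. So $T_3$ is the fibre of a map between the functors given by the correspondences $A\leftarrow Z_k\to Y_3$. We have $|y|\leq5$ on $Z_k$, so that $Z_k\to A$ is proper. It remains to show that $Z_k\to Y_3$ is a submersion with boundary.

We claim that $g_k$ strictly increases when $z$ moves inside $A$ in the direction $y$. Suppose that $z$ and $z+s_0y$ lie in $A$, with $s_0>0$. As $|y|\geq2$, we have $s_0<1$ and $|z\pm y|>1>|z|$.
\begin{itemize}
\item The convex function $s\mapsto|z+sy+y|$ is smaller at $s=-1$ than at $s=0$. It is therefore larger at $s_0$ than at $0$.
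\item The convex function $s\mapsto|z+sy-y|$ is smaller at $s=1$ than at $s=0$. It is therefore smaller at $s_0$ than at $0$.
\end{itemize}
This proves the claim.

Locally on $Y_3$, choose a real frame of $E$ whose last vector is $y$, and write $z=(z',s)\in\RR^{m-1}\times\RR$ in this frame. Consider the continuous map over $Y_3$ given by $(z',s)\mapsto(z',g_k)$. By the claim and the convexity of $A$, it is injective. By the claim and the intermediate value theorem, it is open. It therefore identifies $Z_k$, locally on $Y_3$, with an open subset of $\RR^{m-1}\times(-\infty,0]\times Y_3$, as required.
\end{proof}

\begin{remark}
The last step is the reason for the rotation. Moving in the direction $y$, one enters the open ball around $y$ and leaves the closed ball around $-y$. The intersection of the two balls is thus a family of half-open intervals, and such a family can disappear without changing its compactly supported cohomology.
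\end{remark}

\section{Rotation invariance}

We now let the bundle vary.

\begin{notation}
Let $\cV$ be the ordinary category of pairs $(B,E)$ as in Notation \ref{not:bundle}. A morphism $(B,E)\to(B',E')$ is a continuous map $f\colon B'\to B$ together with a linear isometry $E'\cong f^*E$. We make $\cV$ symmetric monoidal by
\[
(B,E)\otimes(B',E')=(B\times B',E\times E'),\qquad|(e,e')|=\max(|e|,|e'|).
\]
\end{notation}

\begin{lemma}\label{lem:model}
There is an equivalence of commutative monoids $|\cV|\simeq\coprod_n\BU(n)$. Under it, the functor $(B,E)\mapsto\Gamma_c(E;\bS)$ corresponds to $V\mapsto\bS^{-V}$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}$ be the category of nonempty compact convex sets and continuous maps. Let $\mathrm{Vect}^{\mathrm{n}}(B)$ be the groupoid of normed bundles on $B$, symmetric monoidal under the fibrewise sum with the maximum norm. Then $|\cV|$ is the colimit of $\mathrm{Vect}^{\mathrm{n}}$ over $\mathcal{B}^\op$. Since $\mathcal{B}$ has finite products, this colimit is sifted. The monoid structure induced by the fibrewise sum is the one induced by the external sum.

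The functor $\Delta^\op\to\mathcal{B}^\op$ is cofinal, because the singular complex of a convex set is contractible. Hence $|\cV|\simeq|\mathrm{Vect}^{\mathrm{n}}(\Delta^\bullet)|$. The norms on a vector space form a convex set, so forgetting them does not change this realization. What remains is the singular complex of the topological groupoid of complex vector spaces under direct sum.

Finally, $\Gamma_c(E;\bS)$ is the dual of the Thom spectrum of $E$ over the contractible space $B$. This identification is natural in $(B,E)$ and compatible with products.
\end{proof}

\begin{theorem}\label{thm:rotation}
The map of spectra $\kappa\circ J\colon\ku\to\gl K(\bS)$ is null.
\end{theorem}

\begin{proof}
\emph{Step 1: correspondences.} The assignments $(B,E)\mapsto B$, $A$ and $E$ are symmetric monoidal functors $\cV\to\Corr$, where a morphism acts by pullback. The diagonal makes $I$ a commutative algebra in $\Corr$, so $(B,E)\mapsto E\times I$ is lax symmetric monoidal. Restriction to $t\in I$ is a map of algebras $\ev_t\colon I\to\pt$. Consider the correspondences
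\begin{align*}
j&\colon\ A\leftarrow A\to E, & a&\colon\ A\times B\leftarrow A\to A,\\
u&\colon\ \pt\leftarrow B\to B, & \ell&\colon\ \pt\leftarrow A\to B,
\end{align*}
where the left leg of $a$ is the graph of the projection. Their formation commutes with pullback in $B$ and with products. The formation of $X$ also commutes with pullback, and since we use the maximum norm,
\[
X(E\times E')=X(E)\times_IX(E'),\qquad X(0)=I .
\]
Thus $j$, $a$, $u$, $\ell$ and $X$ are symmetric monoidal natural transformations. As $\Corr$ is a $(2,1)$-category, the coherences are equalities between homeomorphisms. They hold because each homeomorphism involved is the evident identification of coordinates.

In the same way, $a\circ(\id_A\times u)\simeq\id_A$, and Lemma \ref{lem:ends} gives equivalences of symmetric monoidal transformations
\begin{equation}\label{eq:ends}
\ev_0\circ X\simeq j,\qquad\ev_3\circ X\simeq j\circ a\circ(\id_A\times\ell).
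\end{equation}

\emph{Step 2: sheaves.} Apply $\Shv$. The functor $u\colon\Sp\to\Shv(B)$ is fully faithful, with image the locally constant sheaves, and $\ell$ takes values in this image. Hence $\ell\simeq u\circ L$ for a unique symmetric monoidal endomorphism $L$ of the constant functor $\cV\to\mathrm{Pr}^L_{\mathrm{st}}$ with value $\Sp$. Taking global sections shows that $L$ is given by tensoring with $\Gamma_c(A;\bS)\simeq\Gamma_c(E;\bS)$. By Lemma \ref{lem:model}, it corresponds to the map of commutative monoids $V\mapsto\bS^{-V}$. The equivalences \eqref{eq:ends} become
\begin{equation}\label{eq:ends2}
\ev_0\circ T\simeq j_!,\qquad\ev_3\circ T\simeq j_!\circ(\id\otimes L).
\end{equation}

All the functors in \eqref{eq:ends2} are strongly continuous. For $T$ this is Proposition \ref{prop:continuous}, and $L$ is an equivalence. The functors induced by morphisms of $\cV$, and the structure maps of the algebra $\Shv(I)$, are pullbacks along proper maps. So \eqref{eq:ends2} consists of equivalences between symmetric monoidal transformations of functors $\cV\to\Catd$.

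\emph{Step 3: motives.} Apply $h$. The commutative algebra $h(I)$ is the unit, so $\ev_0$ and $\ev_3$ induce homotopic maps of commutative algebras $h(I)\to\one$. We obtain a homotopy of symmetric monoidal transformations
\[
h(j_!)\simeq h(j_!)\circ\big(\id\otimes h(L)\big)\colon\ h(A)\to h(E).
\]
The complement of $A$ in $E$ is the product of the sphere bundle with $[1,\infty)$. By Recollection \ref{rec:sheaves}(1), the map $h(j_!)$ is an equivalence. Therefore $\id\otimes h(L)$ is homotopic to the identity, as a symmetric monoidal automorphism of the functor $(B,E)\mapsto h(A)$.

We have $A\cong B\times\RR^{2n}$ over $B$, where $n$ is the rank. By Recollection \ref{rec:sheaves}(2) and (3), the motive $h(A)$ is invertible, and every morphism of $\cV$ induces an equivalence on it. So $(B,E)\mapsto h(A)$ is a map of commutative monoids $|\cV|\to\Pic(\Mot)$. Such maps form a grouplike commutative monoid. Tensoring with the inverse of $h(A)$, we conclude that
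\[
h(L)\colon\ \coprod_n\BU(n)\longrightarrow\mathrm{Aut}(\one)=\GL_1K(\bS)
\]
is null as a map of commutative monoids. Its group completion is $-\kappa\circ J$.
\end{proof}

The $\infty$-category $\Catp$ is symmetric monoidal, and the automorphisms of its unit are $\Pic(\bS)$. The suspension of $J$ thus gives a map of commutative groups $\UU\to\Pic(\Catp)$. Through it, $\UU$ acts on $\Catp$ by tensor product.

\begin{corollary}\label{cor:invariance}
The functor $h\colon\Catp\to\Mot$ factors through $(\Catp)_{h\UU}$. Hence so does every localizing invariant which preserves filtered colimits.
\end{corollary}

\begin{proof}
Since $h$ is symmetric monoidal, it is equivariant for the action of $\UU$ on $\Mot$ given by $\UU\to\Pic(\Catp)\to\Pic(\Mot)$. On spectra, this composite factors through $\Sigma(\kappa\circ J)$. Theorem \ref{thm:rotation} therefore trivializes the action on $\Mot$.
\end{proof}

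\begin{remark}\label{rem:real}
Theorem \ref{thm:rotation} is false for real vector spaces, since $[\bS^1]=-1$ in $K_0(\bS)=\ZZ$. Our argument measures the failure. For real bundles, carry out Construction \ref{con:kernel} with $c$ constantly equal to $-1$. The proof of Proposition \ref{prop:continuous} is unchanged, and the functor at $t=0$ is now $j_!$ composed with the antipodal map. We find that multiplication by $[\bS^{-V}]$ on the invertible motive $h(V)$ is homotopic to the action of $-1\in\GL(V)$, symmetric monoidally in $V$.
\end{remark}

\section{The $K$-theory of Thom spectra}

Throughout this section, $f\colon x\to\ku$ is a map of connective spectra and $G=\Omega^\infty\Sigma x$. We write $\nu$ for the nullhomotopy of $\kappa\circ J$ constructed above.

\begin{recollection}\label{rec:thom}
The Thom spectrum $M$ of $J\circ f$ is a commutative ring spectrum. For a commutative ring spectrum $R$, the space of ring maps $M\to R$ is naturally the space of nullhomotopies of the composite $x\to\pic(\bS)\to\pic(R)$ \cite{ACB}. For $x=\bu$ we get $M=\MU$ and $G=\SU$. For $x=\ku$ we get $M=\MUP$ and $G=\UU$.
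\end{recollection}

\begin{construction}\label{con:lambda}
By naturality of $\kappa$, the two composites
\[
x\to\pic(\bS)\to\pic(M)\to\gl K(M),\qquad
x\to\pic(\bS)\to\gl K(\bS)\to\gl K(M)
\]
agree. The first has a nullhomotopy corresponding to the identity of $M$. The second has the nullhomotopy induced by $\nu$. Their difference is a map $\Sigma x\to\gl K(M)$, and we let
\[
\lambda\colon\bS[G]\to K(M)
\]
be the adjoint map of commutative ring spectra.
\end{construction}

To compute the trace of $\lambda$, we need only one classical fact about the trace.

\begin{recollection}\label{rec:trace}
Let $H$ be a grouplike $\EE_1$-space. Then $\THH(\bS[H])\simeq\bS[\mathrm{B}^{\mathrm{cy}}H]$, where the cyclic bar construction $\mathrm{B}^{\mathrm{cy}}H$ is the free loop space of $\mathrm{B}H$. The composite
\[
\mathrm{B}H\to\Omega^\infty K(\bS[H])\to\Omega^\infty\bS[\mathrm{B}^{\mathrm{cy}}H]
\]
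is induced by the inclusion of constant loops $\mathrm{B}H\to\mathrm{B}^{\mathrm{cy}}H$ \cite{BHM,Schlichtkrull}. This inclusion is a section of the projection $\mathrm{B}^{\mathrm{cy}}H\to\mathrm{B}H$. If $H=\Omega^\infty\mathfrak{h}$ for a connective spectrum $\mathfrak{h}$, the projection is $\Omega^\infty$ of the collapse map $S^1_+\otimes\mathfrak{h}\to S^1\otimes\mathfrak{h}$.
\end{recollection}

\begin{notation}
Let $R$ be a commutative ring spectrum, and let $LR=R^{S^1}$ be its cotensor with the unpointed circle. Evaluation at the base point is a ring map $LR\to R$, split by the constant loops. On commutative ring spectra, $\THH$ is left adjoint to $L$ \cite{MSV}, and we write $\epsilon\colon\THH(LR)\to R$ for the counit. Put
\[
\theta\colon\pic(LR)\xrightarrow{\ \kappa\ }\gl K(LR)\to\gl\THH(LR)\xrightarrow{\ \epsilon\ }\gl R,
\]
and let $P$ be the fibre of $\pic(LR)\to\pic(R)$.
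\end{notation}

\begin{lemma}\label{lem:theta}
The restriction $\theta\colon P\to\gl R$ is an isomorphism on $\pi_n$ for all $n\geq1$.
\end{lemma}

\begin{proof}
Let $\mathfrak{h}$ be the fibre of $\gl LR\to\gl R$, and let $H=\Omega^\infty\mathfrak{h}$. Then $\mathfrak{h}\simeq\tau_{\geq0}\Omega\gl R$ and $\tau_{\geq1}P\simeq\Sigma\mathfrak{h}$. The inclusion of $\mathfrak{h}$ gives a ring map $\bS[H]\to LR$. By naturality and Recollection \ref{rec:trace}, the restriction of $\Omega^\infty\theta$ to $\mathrm{B}H$ is the composite
\[
\mathrm{B}H\to\mathrm{B}^{\mathrm{cy}}H=\Omega^\infty(S^1_+\otimes\mathfrak{h})\xrightarrow{\ \Omega^\infty e\ }\GL_1R .
\]
Here $e\colon S^1_+\otimes\mathfrak{h}\to\gl R$ is adjoint to $\mathfrak{h}\to\gl LR\to(\gl R)^{S^1_+}$.

By the definition of $\mathfrak{h}$, the map $e$ is the collapse $S^1_+\otimes\mathfrak{h}\to\Sigma\mathfrak{h}$ followed by the connected cover $\Sigma\mathfrak{h}\simeq\tau_{\geq1}\gl R\to\gl R$. The first map in the display is a section of the collapse. The composite is therefore the inclusion of the identity component of $\GL_1R$.
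\end{proof}

\begin{theorem}\label{thm:splitting}
The map of commutative $M$-algebras $M\otimes\bS[G]\to\THH(M)$ induced by $\lambda$ and the trace is an equivalence.
\end{theorem}

\begin{proof}
Let $R$ be a commutative $M$-algebra. We must show that the induced map
\begin{equation}\label{eq:points}
\Map_M(\THH(M),R)\longrightarrow\Map_M(M\otimes\bS[G],R)\simeq\Map(\Sigma x,\gl R)
\end{equation}
on spaces of commutative $M$-algebra maps is an equivalence.

A point of the source is a lift $g\colon M\to LR$ of the structure map $M\to R$, and the corresponding map is $\epsilon\circ\THH(g)$. By Recollection \ref{rec:thom}, the lift $g$ is the same as a nullhomotopy $n_g$ of $x\to\pic(LR)$ lying over the given nullhomotopy of $x\to\pic(R)$. The source of \eqref{eq:points} is thus a torsor under $\Map(\Sigma x,P)$. It is nonempty, since it contains the constant loop.

By Construction \ref{con:lambda} and naturality, \eqref{eq:points} sends $g$ to the difference of two nullhomotopies of the same map $x\to\gl R$. One is $\theta(n_g)$. The other is the image of $\nu$ under $K(\bS)\to\THH(\bS)=\bS\to R$, which does not depend on $g$. Hence \eqref{eq:points} is a map of torsors over
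\[
\theta_*\colon\Map(\Sigma x,P)\to\Map(\Sigma x,\gl R).
\]
As $\Sigma x$ is $1$-connective, this is an equivalence by Lemma \ref{lem:theta}.
\end{proof}

\section{Relative theories as homotopy orbits}

We keep the notation of the previous section.

\begin{construction}
The map $\lambda$ is adjoint to a map $\one[G]\to h(M)$ of commutative algebras in $\Mot$. If $\cC$ is $M$-linear, then $h(\cC)$ is an $h(M)$-module, and so it carries an action of $G$. We define the \emph{relative motive} by
\[
h(\cC/M):=h(\cC)\otimes_{\one[G]}\one\simeq h(\cC)_{hG}.
\]
This is a lax symmetric monoidal functor of $\cC$. Both $K$ and $\THH$ preserve colimits of motives. Its $K$-theory is therefore $K(\cC/M):=K(\cC)_{hG}$, and its cyclotomic realization is $\THH(\cC)_{hG}$.
\end{construction}

\begin{proposition}\label{prop:base}
The commutative cyclotomic ring spectrum $\THH(M)_{hG}$ has underlying commutative ring spectrum $M$. More precisely, the composite $M\to\THH(M)\to\THH(M)_{hG}$ is an equivalence.
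\end{proposition}

\begin{proof}
By Theorem \ref{thm:splitting}, the target is $(M\otimes\bS[G])\otimes_{\bS[G]}\bS$.
\end{proof}

\begin{theorem}\label{thm:orbits}
Let $(M,G)$ be $(\MU,\SU)$ or $(\MUP,\UU)$. There is an equivalence
\[
\THH(\cC)_{hG}\simeq\THH(\cC/M)
\]
of lax $\EE_2$-monoidal functors from $M$-linear categories to spectra with circle action.
\end{theorem}

\begin{proof}
The composite $\bS[G]\to\THH(M)\to M$ is equivariant for the trivial circle actions on its source and target. It is therefore given by a map of commutative ring spectra $\bS[G]\to M^{\CP^\infty}$. The underlying $\EE_3$-map is classified by a pointed map
\[
\mathrm{B}^3G\to\mathrm{B}^3\GL_1(M^{\CP^\infty}).
\]
The homotopy groups of the target are concentrated in odd degrees. The source is $\BU\langle6\rangle$ or $\mathrm{BSU}$. Both are simply connected, with free integral homology concentrated in even degrees \cite{AHS}, so they have cell structures with only even cells. The map is thus null.

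It follows that $\bS[G]\to\THH(M)\to M$ is homotopic to $\bS[G]\to\bS\to M$, as a map of $\EE_3$-algebras with circle action. For $\THH(M)$-modules $N$ with circle action, we obtain an equivariant, $\EE_2$-monoidal natural transformation
\[
N\otimes_{\bS[G]}\bS\longrightarrow N\otimes_{\THH(M)}M .
\]
To check that it is an equivalence, we may forget the circle actions. Both sides preserve colimits, so it suffices to take $N=\THH(M)$. In that case, precomposing with the equivalence of Proposition \ref{prop:base} gives the identity of $M$. Now take $N=\THH(\cC)$.
\end{proof}

We use Theorem \ref{thm:orbits} to regard $\THH(\cC/M)$ as a cyclotomic spectrum, and we write $\TC(\cC/M)$ for its topological cyclic homology. Applying the cyclotomic trace to the motive $h(\cC/M)$ gives a map $K(\cC/M)\to\TC(\cC/M)$.

\begin{corollary}\label{cor:tc}
Let $R$ be a connective associative $\MU$-algebra, and let $p$ be a prime.
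\begin{enumerate}
\item The map $\TC(R)_{h\SU}\to\TC(R/\MU)$ is a $p$-adic equivalence.
\item Let $R\to R'$ be a map of such algebras which is surjective on $\pi_0$ with nilpotent kernel. Then the following square is cartesian after $p$-completion:
\[
\begin{array}{ccc}
K(R/\MU)&\longrightarrow&\TC(R/\MU)\\
\downarrow&&\downarrow\\
K(R'/\MU)&\longrightarrow&\TC(R'/\MU).
\end{array}
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Clausen, Mathew and Morrow prove that $\TC/p$ preserves colimits of connective cyclotomic spectra \cite{CMM}. This gives (1). The absolute version of the square in (2) is cartesian by the Dundas--Goodwillie--McCarthy theorem \cite{DGM}. It is $\SU$-equivariant, because the action is defined on motives. Taking homotopy orbits and using (1) gives the result.
\end{proof}

\begin{remark}\label{rem:descent}
Let $R$ be a commutative $\MU$-algebra. Since $\bS\otimes_{\bS[\SU]}\bS\simeq\bS[\mathrm{BSU}]$, the \v{C}ech nerve of $h(R)\to h(R/\MU)$ has terms
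\[
h(R/\MU)\otimes\bS[\mathrm{BSU}^n],\qquad n\geq0 .
\]
Its cyclotomic realization is the \v{C}ech nerve of $\THH(R)\to\THH(R)_{h\SU}$, and the factors $\bS[\mathrm{BSU}^n]$ have the trivial cyclotomic structure. Covers of this kind are used in \cite{HRW} to compute the motivic filtration on $\TC$. We see that this resolution receives a trace map from a cosimplicial commutative ring spectrum with terms $K(R/\MU)\otimes\bS[\mathrm{BSU}^n]$.
\end{remark}

\begin{warning}
The functor $\cC\mapsto\THH(\cC)_{hG}$ is lax symmetric monoidal, but we have identified it with $\THH(\cC/M)$ only as a lax $\EE_2$-monoidal functor. We do not know whether the circle action on $\THH(\MU)_{h\SU}\simeq\MU$ is trivial as an action on a commutative ring spectrum. In particular, we do not claim that the Frobenius obtained here agrees with the one in \cite{CL}.
\end{warning}

\end{document}
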